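# Stationary varifolds of infinite density for anisotropic surface energies in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the area ratios of a stationary integral varifold need not be bounded when area is replaced by an elliptic anisotropic surface energy $\gamma(n)$. For a $C^\infty$-dense set of smooth even elliptic $\gamma$ on $\mathbb R^3$, we construct a stationary integral 2-varifold in the unit ball whose mass in $B_r$ is comparable to $r^{2-\beta}$, with $\beta>0$. In particular, $\gamma$ may be arbitrarily close to the area integrand. A second example has bounded area ratios, but has no density at the origin and none of its tangent varifolds there is a cone. With real multiplicities at least one, both examples exist for an open dense set of $\gamma$. The proof writes equilibrium as a conservation law for the classical surface stress matrix. The antisymmetric part of this matrix permits a diffuse solution that concentrates at a point, and a structure-preserving discretization turns it into a polyhedral surface in exact equilibrium.

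## 1 Introduction

The energy of a crystalline interface depends on its orientation. For a surface $\Gamma\subset\mathbb R^3$ with unit normal $n$, it is modelled by
$$W(\Gamma)=\int_\Gamma\gamma(n)\,dA .\tag{1.1}$$
Equilibria with junctions and multiple sheets, as well as weak limits of smooth equilibria, are described by stationary varifolds $V$. When $\gamma\equiv1$, the mass ratio $r^{-2}\|V\|(B_r)$ is nondecreasing in $r$ [1]. Consequently the density exists at every point, tangent varifolds are cones, and
$$\|V\|(B_r)\le Cr^2\,\|V\|(B_1),\qquad 0<r\le1 .\tag{1.2}$$

Allard [2] showed that an exact monotonicity formula essentially singles out the area integrand, up to linear changes of variables. Parts of the anisotropic theory have since been developed without one. These include rectifiability [9], regularity under additional hypotheses [3, 13], and a Michael–Simon inequality near the area integrand [11]; see [12] for a recent account. The bound (1.2), which allows a constant, is not excluded by [2]. It holds for minimizing boundaries by comparison with balls. Its absence is a main difficulty in anisotropic min–max theory [8], where De Philippis, De Rosa and Li [10] eventually obtained density bounds from the min–max construction itself.

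To our knowledge it has remained open whether stationarity alone gives (1.2), or even finite density, for integral varifolds of codimension one. The aim of this paper is to answer this question negatively, in the lowest possible dimension and arbitrarily near the area integrand.

A related formulation appears in numerical analysis. Bao and Li [4, 5] put the weighted curvature in divergence form using a matrix $G_k(n)$ that is the sum of a positive definite and an antisymmetric part. They add a stabilizing term that leaves the equation unchanged but secures a pointwise inequality after discretization. The restriction of $G_k(n)$ to the tangent plane is the classical surface stress used here. The construction has four ingredients:

1. the conservative form, with the matrix field rather than the surface as the unknown;
2. the antisymmetric part, thanks to which the stresses of flat sheets generically fill an open cone of $3\times3$ matrices;
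3. a stabilized decomposition of the stress, in which every lattice direction receives a strictly positive weight without changing the equation;
4. a local equilibrium lemma, which removes the discretization error exactly by corrections smaller than these weights.

Realizing diffuse data by polyhedral chains is an idea of Burago and Ivanov [7], who prescribed the distribution of tangent planes. Approximating stress fields by frameworks is familiar from truss theory [6]. Here the chain must be in exact equilibrium, with positive integer weights, on infinitely many scales.

Section 2 gives the conservative formulation and the main result. Section 3 constructs the diffuse solution, and Section 4 discretizes it and proves the theorem. Section 5 contains extensions, and Section 6 concludes.

## 2 A conservative formulation for stationary varifolds

### 2.1 The equilibrium equation

Let $\mathcal E$ be the set of positive, even, one-homogeneous functions $\gamma\in C^\infty(\mathbb R^3\setminus\{0\})$ that are *elliptic*, meaning that $v\cdot\nabla^2\gamma(n)v>0$ for $n\in\mathbb S^2$ and $0\ne v\perp n$. It carries the topology of $C^\infty(\mathbb S^2)$. The Cahn–Hoffman vector $\xi=\nabla\gamma$ [14] is odd, and
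$$\xi(n)\cdot n=\gamma(n),\qquad \xi(m)\cdot n<\gamma(n)\quad\text{for unit vectors } m\ne n .\tag{2.1}$$

A rectifiable varifold $V$ is given by a 2-rectifiable set $\Sigma$ with normal $\pm n$ and a multiplicity $\theta\ge0$. Its mass is $\|V\|=\theta\,\mathcal H^2\llcorner\Sigma$. It is *integral* if $\theta$ takes integer values. Differentiating (1.1) along $x\mapsto x+t\Phi(x)$ gives
$$\delta V(\Phi)=\int\big(\gamma(n)\operatorname{div}\Phi-n\cdot D\Phi\,\xi(n)\big)\,d\|V\|,\qquad (D\Phi)_{ij}=\partial_j\Phi_i .\tag{2.2}$$
We call $V$ *stationary* if $\delta V(\Phi)=0$ for all $\Phi\in C^1_c$.

### 2.2 The surface energy matrix

The matrix of [4, 5] is
$$G_k(n)=\big(\gamma(n)I+k(n)\,nn^T\big)+G^{(a)}(n),\qquad G^{(a)}(n)=\xi n^T-n\xi^T ,$$
where $k\ge0$ is the stabilizing function. Its restriction to the tangent plane is the classical surface stress
$$S(n):=G_k(n)(I-nn^T)=\gamma(n)I-n\,\xi(n)^T .$$
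This matrix is even in $n$ and independent of $k$. Equation (2.2) reads $\delta V(\Phi)=\int S(n):D\Phi\,d\|V\|$, so stationarity is the conservation law
$$\operatorname{div}\big(S(n)\|V\|\big)=0,$$
with the divergence taken row by row. Direct computation gives
$$S(n)n=0,\qquad S(n)(t\times n)=t\times\xi(n)\quad\text{for } t\perp n .\tag{2.3}$$

The usual proof of monotonicity shows that only the antisymmetric part can cause a loss in (1.2).

**Proposition 2.1.** *Let $\alpha=\max_{\mathbb S^2}\|G^{(a)}\|/\gamma$, with the operator norm, and let $s=4/(1+\sqrt{1+\alpha^2})\ge2-\alpha^2/2$. If $V$ is stationary, then $r^{-s}\int_{B_r}\gamma(n)\,d\|V\|$ is nondecreasing in $r$.*

*Proof.* We have $\operatorname{tr}S=2\gamma$ and $|\xi|^2=\gamma^2+\|G^{(a)}\|^2$. Hence $e\cdot Se\le(\gamma+|\xi|)/2\le2\gamma/s$ for every unit vector $e$. Let $\eta$ be a nonincreasing cutoff and put $I(r)=\int\gamma\,\eta(|x|/r)\,d\|V\|$. Testing with $\Phi=\eta(|x|/r)x$ gives $rI'\ge sI$. Now let $\eta$ tend to the indicator of $[0,1)$. ∎

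### 2.3 Chains and loads

A *chain* is a sum $V=\sum_fc_f[f]$ of nondegenerate triangles with real weights, locally finite in $\mathbb R^3\setminus\{0\}$. Its multiplicity is $\theta=\sum_fc_f\mathbf 1_f$, and $\delta V$ is defined by linearity. If $\theta\ge0$ almost everywhere, the chain is a varifold in $\mathbb R^3\setminus\{0\}$.

For $p\ne q$ and $F\perp q-p$, the *load* $\langle p,q;F\rangle$ is the functional
$$\Phi\mapsto F\cdot\int_0^1\Phi\big(p+t(q-p)\big)\,dt .$$
We call $F$ its *resultant*.

**Lemma 2.2.**

(i) *Let $f=(p_1,p_2,p_3)$ have unit normal $n$ in the direction of $(p_2-p_1)\times(p_3-p_1)$. With $p_4=p_1$,*
$$\delta[f]=\sum_{i=1}^3\big\langle p_i,p_{i+1};(p_{i+1}-p_i)\times\xi(n)\big\rangle .\tag{2.4}$$
*The total resultant is zero.*

(ii) *Let $f_1,f_2$ be non-coplanar triangles with a common edge. Every load on that edge is a linear combination of $\delta[f_1]$, $\delta[f_2]$ and loads on their other edges.*

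*Proof.* Part (i) follows from (2.3) and the divergence theorem in the plane of $f$.

For (ii), let $t$ be the common edge vector and $n_1,n_2$ the normals. The vectors $t\times\xi(n_i)$ are nonzero, and it suffices to show that they are independent. If they are not, then after possibly changing the sign of $n_2$ we have $\xi(n_1)-\lambda\xi(n_2)\parallel t$ for some $\lambda>0$. Multiplying by $n_1$ and using (2.1) gives $\lambda>1$. Multiplying by $n_2$ gives $\lambda<1$, a contradiction. ∎

### 2.4 Main results

**Theorem 2.3.** *There are an open dense set $\mathcal O\subset\mathcal E$ and a subset $\mathcal O'\subset\mathcal O$, dense in $\mathcal E$, with the following property. For each $\gamma\in\mathcal O$ there is $\beta_0>0$ such that, for every $\beta\in[0,\beta_0]$, some chain $V$ is a stationary varifold in $\mathbb R^3$ and satisfies:*

(i) *There are constants $c,C>0$ with*
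$$c\,r^{2-\beta}\le\|V\|(B_r)\le C\,r^{2-\beta}\qquad\text{for all } r>0,$$
*and $\theta\ge1$ holds $\|V\|$-a.e. in $B_1$.*

(ii) *If $\gamma\in\mathcal O'$, and $\beta=0$ or $1/\beta\in\mathbb N$, then $V$ is integral in $B_1$.*

(iii) *If $\beta=0$, then $r^{-2}\|V\|(B_r)$ has no limit as $r\to0$. The tangent varifolds at the origin are not unique, and none of them is a cone.*

Taking $\beta=1/L$ with $L$ large gives the answer to the question in the introduction.

**Corollary 2.4.** *Every neighbourhood of the area integrand in $\mathcal E$ contains a $\gamma$ that admits a stationary integral varifold in $B_1\subset\mathbb R^3$ with infinite density at the origin. For this $\gamma$, (1.2) fails for every constant $C$.*

By Proposition 2.1, the loss can be no worse than a power, with $\beta\le\alpha^2/2$.

## 3 A diffuse solution with positive weights

We use the following elementary fact twice.

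**(P)** Given pairwise non-parallel unit vectors $n_1,\dots,n_l$ and arbitrary $c_1,\dots,c_l\in\mathbb R^3$, there is a smooth, even, one-homogeneous $\varphi$ with $\nabla\varphi(n_i)=c_i$, depending linearly on the $c_i$.

Indeed, take $\varphi(y)=\sum_i\psi_i(y)\,c_i\cdot y$. Here $\psi_i$ is odd and zero-homogeneous, equals $1$ near $n_i$, and vanishes near the other $n_j$.

### 3.1 An interior stress

Let $Z$ be the set of pairs $(x,N)\in\mathbb S^2\times\mathbb R^{3\times3}$ with $Nx=0$ and $|N|=1$. It is a compact manifold of dimension $7$. Consider the condition

**(H)** There is no $(x,N)\in Z$ such that $\xi(n)\cdot Nn=0$ for all unit $n\perp x$.

It fails for the area integrand, as one sees by taking $N=xy^T$ with $y\perp x$.

**Lemma 3.1.** *Condition (H) holds on an open dense subset of $\mathcal E$.*

*Proof.* Openness follows from the compactness of $Z$.

For density, fix $\gamma$ and $(x_0,N_0)\in Z$. Choose eight pairwise non-parallel unit vectors $n_i\perp x_0$ with $N_0n_i\ne0$. Extend them smoothly to unit vectors $n_i(x)\perp x$ for $x$ near $x_0$. By (P) there are $\varphi_1,\dots,\varphi_8$ such that the matrix $\big(\nabla\varphi_l(n_i(x))\cdot Nn_i(x)\big)_{i,l}$ is invertible on a neighbourhood $U$ of $(x_0,N_0)$.

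Cover $Z$ by finitely many such sets $U$. List all the associated functions as $\varphi_1,\dots,\varphi_A$, and put $\gamma_c=\gamma+\sum_lc_l\varphi_l$. In each $U\times\mathbb R^A$, the eight equations $\nabla\gamma_c(n_i(x))\cdot Nn_i(x)=0$ define a submanifold of dimension $7+A-8<A$. Its projection to $\mathbb R^A$ is a null set. Thus $\gamma_c$ satisfies (H) for almost every small $c$. ∎

Let $K\subset\mathbb R^{3\times3}$ be the convex cone generated by all the $S(n)$, and put
$$T_0(x)=\frac1{|x|}\int_{\mathbb S^2\cap x^\perp}S(n)\,d\mathcal H^1(n).$$
This field is smooth away from the origin and homogeneous of degree $-1$. It is the total stress of all planes through the origin, in the sense that
$$\int_{\mathbb R^3}T_0:D\Phi\,dx=\int_{\mathbb S^2}\int_{n^\perp}S(n):D\Phi\,d\mathcal H^2\,dn .$$
Each plane is stationary, so $\operatorname{div}T_0=0$.

**Lemma 3.2.** *Under (H), $T_0(x)$ is an interior point of $K$ for every $x\in\mathbb S^2$.*

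*Proof.* Otherwise there is $M\ne0$ with $M:S(n)\ge0$ for all $n$ and $M:T_0(x)\le0$. Then $M:S(n)=0$ for all $n\perp x$.

Put $N=(\operatorname{tr}M)I-M^T$. This matrix is nonzero, since $\operatorname{tr}N=2\operatorname{tr}M$, and $M:S(n)=\xi(n)\cdot Nn$. Condition (H) forces $N(I-xx^T)=0$, so $N=vx^T$ with $v\ne0$. Hence $(\xi(n)\cdot v)(n\cdot x)\ge0$ for all $n$.

The second factor changes sign across the circle $n\perp x$, so $\xi(n)\cdot v=0$ on that circle. The matrix $vy^T$, with $0\ne y\perp x$, now contradicts (H). ∎

### 3.2 A stabilized decomposition

Let $\mathcal T_R$ be the set of nondegenerate triangles with vertices in $\mathbb Z^3$ and all edge lengths at most $R$. Let $\mathcal P_R$ be the finite set of pairs $P=(u,v)$ with $(0,u,v)\in\mathcal T_R$. We identify $P$ with the parallelogram spanned by $u$ and $v$, which is a union of two triangles of $\mathcal T_R$. Put $n_P=u\times v/|u\times v|$ and $\xi_P=\xi(n_P)$. Then
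$$S_P:=|u\times v|\,S(n_P)=(v\times\xi_P)u^T-(u\times\xi_P)v^T .\tag{3.1}$$
To check this, apply both sides to $n_P$, $u\times n_P$ and $v\times n_P$, and use (2.3).

**Proposition 3.3.** *Let $\gamma_0$ satisfy (H), and let $R$ be sufficiently large. There are a neighbourhood $\mathcal U$ of $\gamma_0$ and $\beta_0\in(0,\frac12]$ such that the following holds for $\gamma\in\mathcal U$ and $\beta\in[0,\beta_0]$. There exist smooth, strictly positive functions $a_P$ on $\mathbb R^3\setminus\{0\}$, one for every $P\in\mathcal P_R$ and homogeneous of degree $-1-\beta$, such that*
$$T:=\sum_{P\in\mathcal P_R}a_PS_P\qquad\text{satisfies}\qquad\operatorname{div}T=0 .$$

*Proof.* With $\hat x=x/|x|$, define
$$T=|x|^{-\beta}\Big(T_0+\frac\beta{1-\beta}\,T_0\hat x\hat x^T\Big).$$
The field $g=|x|^{-\beta-1}T_0\hat x$ is homogeneous of degree $-2-\beta$, so $\operatorname{div}(gx^T)=(1-\beta)g$. Also $\operatorname{div}(|x|^{-\beta}T_0)=-\beta g$. Therefore $\operatorname{div}T=0$.

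Let $K_R$ be the cone generated by the $S_P$. Rational directions are dense in $\mathbb S^2$, so the interiors of the increasing cones $K_R$ exhaust the interior of $K$. By Lemma 3.2 and compactness, $T_0(\mathbb S^2)\subset\operatorname{int}K_R$ for $\gamma_0$ and large $R$. By continuity, $T(\mathbb S^2)\subset\operatorname{int}K_R$ for nearby $\gamma$ and small $\beta$.

An interior point of $K_R$ is a combination of all the $S_P$ with strictly positive coefficients: subtract a small multiple of $\sum_PS_P$ and then add it back. Since the $S_P$ span $\mathbb R^{3\times3}$, the coefficients can be chosen locally as smooth functions of $x\in\mathbb S^2$. Glue these choices by a partition of unity and extend by homogeneity. ∎

## 4 A structure-preserving discretization

### 4.1 Local equilibrium

Fix a set $Q\subset\mathbb Z^3$ of $85$ points such that no four are coplanar and no two of its triangles are parallel. It is obtained by scaling generic rational points. We say that $Q$ is *solvable* if every sum of loads on its edges with total resultant zero is the first variation of a chain with vertices in $Q$.

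A *star* $(p,Y)$ consists of a point $p$ and a five-point set $Y$ such that any three of the vectors $q-p$, $q\in Y$, are independent. It is *solvable* if every load on a spoke $[p,q]$ is a linear combination of the $\delta[(p,q',q'')]$, with $q',q''\in Y$, and of loads on edges of $Y$.

**Lemma 4.1.** *In (2.4), replace $\xi(n)$ by an independent variable $\xi_f\in\mathbb R^3$ for each triangle $f$. Then any given star, and the set $Q$, are solvable outside the zero set of a nonzero polynomial in the $\xi_f$.*

*Proof.* Both properties say that a matrix with entries linear in the $\xi_f$ has its largest possible rank. It therefore suffices to find one successful choice of the $\xi_f$.

We argue by duality. A linear functional on loads is a family of vectors $w(p,q)=-w(q,p)$ perpendicular to $q-p$, acting by
$$\langle p,q;(q-p)\times v\rangle\mapsto v\cdot w(p,q).$$
It annihilates $\delta[f]$, for $f=(p,q,r)$, exactly when
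$$\xi_f\cdot dw(f)=0,\qquad dw(f):=w(p,q)+w(q,r)+w(r,p).\tag{4.1}$$
The components of the resultant correspond to the *trivial* families $w(p,q)=c\times(q-p)$, $c\in\mathbb R^3$.

*Stars.* Write $Y=\{q_i:i\in\mathbb Z/5\}$ and $w_i=w(p,q_i)$. We must show that (4.1) forces $w_i=0$ when $w$ vanishes on the edges of $Y$. For $j=i+1,i+2$, choose $\xi_{(p,q_i,q_j)}=q_j-p$. This assigns one vector to each of the ten triangles. Since $w_j\perp q_j-p$, equation (4.1) becomes $(q_j-p)\cdot w_i=0$. Thus $w_i$ is orthogonal to three independent vectors and vanishes.

*The set $Q$.* We must make every solution of (4.1) trivial. Split $Q$ into $17$ groups of five points. First choose the $\xi_f$ for the triangles not contained in a single group. Choose them generically, so that for every group $Y$:

- all stars $(p,Y)$ with $p\in Q\setminus Y$ are solvable;
- for distinct $p,p'\in Q\setminus Y$, the vectors $\xi_{(p,p',q)}$, $q\in Y$, together with $p'-p$ span $\mathbb R^3$.

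Suppose that a solution of the corresponding equations (4.1) vanishes on the edges of some group. By the first property it vanishes on all spokes to that group, and by the second it vanishes everywhere. A group has ten edges, so the solution space has dimension at most $20$.

Now suppose that a solution has $dw=0$ on all triangles of a group $Y$. On $Y$ we can then write $w(q,q')=U(q')-U(q)$, with $(U(q')-U(q))\cdot(q'-q)=0$. A complete bar framework in general position is infinitesimally rigid, so $w$ agrees on $Y$ with a trivial family. By the previous paragraph, $w$ is trivial.

Consequently, as long as a nontrivial solution $w$ remains, any unused group contains a triangle $f$ with $dw(f)\ne0$. Imposing (4.1) for this triangle with $\xi_f=dw(f)$ lowers the dimension by one. After at most $17$ steps only the three-dimensional trivial space remains. ∎

Let $d=\operatorname{diam}(Q\cup\{0\})$, and from now on take $R\ge4d+4$. For each $p\in\frac12\mathbb Z^3\setminus Q$ with $|p|\le R$, fix a star $(p,Y_p)$ with $Y_p\subset Q$. Its points can be chosen one at a time, because at each step at most six planes must be avoided and each contains at most three points of $Q$. Call $\gamma$ *$R$-generic* if $Q$ and all these stars are solvable.

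**Lemma 4.2.** *The $R$-generic integrands form an open dense subset of $\mathcal E$. Those that also satisfy $\xi_P\in\mathbb Q^3$ for all $P\in\mathcal P_R$ are dense.*

*Proof.* The triangles of $Q$ are pairwise non-parallel. So are the ten triangles of each star, since they lie in distinct planes through $p$. By Lemma 4.1, each of the finitely many conditions therefore holds outside the zero set of a nonzero polynomial in the values of $\xi$ at finitely many pairwise non-parallel normals. The conditions are open.

By (P), these values and the $\xi_P$ can be moved freely, one vector for each normal line, by $C^\infty$-small changes of $\gamma$. Choose rational values off the zero sets. ∎

### 4.2 Transfer of loads between lattices

Fix a linear map $F\mapsto\sigma_0(F)$, where $\sigma_0(F)$ is a sum of loads on edges of $Q$ with total resultant $F$. Let $\sigma_z(F)$ be its translate by $z\in\mathbb Z^3$. Call a triangle *subordinate* if its vertices lie in $\frac12\mathbb Z^3$ and it is contained in a triangle of $\mathcal T_R$.

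**Lemma 4.3.** *Let $\gamma$ be $R$-generic. Let $i\in\{-1,0,1\}$, let $p,p'\in2^i\mathbb Z^3$ with $0<|p-p'|\le2^iR$, and let $z\in\mathbb Z^3$. Then*
$$\langle p,p';F\rangle-\sigma_z(F)=\delta E,\tag{4.2}$$
*where $E$ is a finite chain of subordinate triangles with weights linear in $F$.*

*Proof.* We first obtain (4.2) when $p,p'\in\frac12\mathbb Z^3$ lie within distance $R$ of $z$, without asking that the triangles be subordinate. By translation, take $z=0$.

Choose $q_1,q_2\in Q$ such that $p,p',q_1,q_2$ are not coplanar. Lemma 2.2(ii) replaces the load by loads on spokes from $p$ and $p'$ to $Q$. If $p\in Q$, its spokes are already edges of $Q$. Otherwise, a load on $[p,q]$ with $q\notin Y_p$ is moved to spokes of $(p,Y_p)$ and edges of $Q$, by Lemma 2.2(ii) applied to two triangles $(p,q,q')$ with $q'\in Y_p$. Solvability of the star then moves all these loads to $Q$. We treat $p'$ in the same way.

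The total resultant is still $F$, so solvability of $Q$ gives (4.2). The triangles used have the forms
$$(p,p',q),\quad(p,q,q'),\quad(p',q,q'),\quad(q,q',q''),\qquad q,q',q''\in Q+z .$$

We now apply this with $z$ a lattice point within distance $1$ of the midpoint of $[p,p']$.

- If $i=0$, then $|p-q|\le R/2+d+1\le R$, and likewise for $p'$. All the triangles belong to $\mathcal T_R$.
- If $i=-1$, then $|p-q|\le R/4+d+1\le R/2$, and likewise for $p'$. The triangle $(p,p',q)$ lies in $(2p-q,2p'-q,q)\in\mathcal T_R$. The triangle $(p,q,q')$ lies in $(2p-q,q,q')\in\mathcal T_R$, and similarly for $p'$.
- If $i=1$, split the segment at its midpoint and use the case $i=0$.

It remains to move $z$. If $|z'-z|=1$, apply the first part of the proof to each load in $\sigma_{z'}(F)$. All vertices involved are lattice points at mutual distance at most $d+1$. Thus $\sigma_{z'}(F)-\sigma_z(F)$ is the first variation of a chain in $\mathcal T_R$. Repeating this step reaches any $z$. Linearity is obtained by making the choices for a basis of admissible vectors $F$. ∎

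### 4.3 Proof of Theorem 2.3

For each $\gamma_0$ satisfying (H), take $R\ge4d+4$ and an open $\mathcal U$ from Proposition 3.3. Let $\mathcal O$ be the union, over all $\gamma_0$, of the sets of $R$-generic elements of $\mathcal U$. Define $\mathcal O'$ in the same way, requiring also that all $\xi_P$ be rational. By Lemmas 3.1 and 4.2, $\mathcal O$ is open and dense and $\mathcal O'$ is dense.

Fix such $\gamma$ and $R$, and fix $\beta\in[0,\beta_0]$, with $T$ and $a_P$ as in Proposition 3.3. Let $h$ be a small negative power of $2$. For $j\in\mathbb Z$ put
$$h_j=2^{-j}h,\qquad\Lambda_j=h_j\mathbb Z^3,\qquad\varepsilon_j=h^3\,2^{-j(1-\beta)},$$
$$A_j=[-2^{1-j},2^{1-j})^3\setminus[-2^{-j},2^{-j})^3 .$$
In Steps 1–4, constants are independent of $h$ and $j$.

**Step 1: the main chain.** Choose a smooth $\chi\ge0$, positive on $\overline{A_0}$ and supported in $\{\frac34<|x|_\infty<3\}$, such that the functions $\chi_j(x)=\chi(2^jx)$ sum to $1$ on $\mathbb R^3\setminus\{0\}$. Put $b_P^j=\chi_ja_P$ and
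$$V_j=\sum_{z\in\Lambda_j}\sum_{P\in\mathcal P_R}h_j\,b^j_P(z)\,[z+h_jP].$$
Here each parallelogram stands for its two triangles. By (2.4) the loads on the diagonals cancel. Writing $b=b_P^j$ and $P=(u,v)$, we obtain
$$\begin{aligned}\delta V_j=\sum_{z,P}h_j^2\Big\{&\big(b(z)-b(z-h_jv)\big)\langle z,z+h_ju;\,u\times\xi_P\rangle\\&-\big(b(z)-b(z-h_ju)\big)\langle z,z+h_jv;\,v\times\xi_P\rangle\Big\}.\end{aligned}\tag{4.3}$$

We have $|\nabla^lb|\le C2^{j(1+\beta+l)}$ for $l=1,2$. Thus each load in (4.3) has resultant of size at most $C\varepsilon_j$. By Taylor's formula and (3.1), the total resultant of the loads attached to the node $z$ is
$$F_j(z)=-\int_{z+[0,h_j)^3}\operatorname{div}(\chi_jT)\,dx+O(h\varepsilon_j).\tag{4.4}$$

**Step 2: collecting the loads.** Tile $A_j$ by half-open cubes $\omega$ of side $2h_j$ with corners in $\Lambda_{j-1}$. Let $z_\omega$ be the lower corner of $\omega$. Let $\sigma_\omega(F)$ be the copy of $\sigma_0(F)$ on $z_\omega+h_jQ$, with the same resultant.

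For small $h$, only the levels $i=j-1,j,j+1$ attach nonzero loads to nodes in $\omega$. For each of these levels, $\omega$ is a disjoint union of cells $z+[0,h_i)^3$. Since $\sum_i\operatorname{div}(\chi_iT)=0$, equation (4.4) gives
$$r_\omega:=\sum_i\sum_{z\in\Lambda_i\cap\omega}F_i(z)=O(h\varepsilon_j).\tag{4.5}$$

Apply Lemma 4.3, dilated by $h_j$, to each load attached to a node in $\omega$, with base point $z_\omega$. Up to translation and dilation only finitely many configurations occur, and their number does not depend on $h$. We fix one identity (4.2) for each. A load with resultant $F$ then costs a bounded number of triangles within distance $Ch_j$ of $\omega$, with weights at most $C|F|/h_j$. We get
$$\delta\Big(\sum_jV_j\Big)=\sum_\omega\sigma_\omega(r_\omega)+\delta E_1 .\tag{4.6}$$
The weights of $E_1$ arising from a cube in $A_j$ are at most $C\varepsilon_j/h_j=Ch^22^{j\beta}$.

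**Step 3: removing the remainders.** For each cube $\omega''$, follow the outward radial ray from its centre. The ray meets a sequence of distinct cubes, and consecutive ones touch. For touching cubes $\omega,\omega'$, let $J(\omega,\omega')$ be the sum of $r_{\omega''}$ over all rays that step from $\omega$ to $\omega'$.

Let $\omega\subset A_j$. A ray meeting $\omega$ starts in some $A_i$ with $i\ge j$, and its direction lies in a fixed cap of angular radius $Ch$. For each $i$ there are at most $C/h$ such starting cubes. By (4.5) and $\beta\le\frac12$, the sum defining $J$ converges absolutely, and
$$|J(\omega,\omega')|\le C\sum_{i\ge j}\varepsilon_i\le C\varepsilon_j .$$

Every ray that enters a cube also leaves it. Hence $\sum_{\omega'}\big(J(\omega,\omega')-J(\omega',\omega)\big)=r_\omega$, and
$$\sum_\omega\sigma_\omega(r_\omega)=\sum_{(\omega,\omega')}\Big(\sigma_\omega\big(J(\omega,\omega')\big)-\sigma_{\omega'}\big(J(\omega,\omega')\big)\Big).$$
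Each cube touches a bounded number of others, and their levels differ from its own by at most one. Apply Lemma 4.3, at the level of $\omega$, to the loads in $\sigma_{\omega'}$. This expresses the right-hand side as $\delta E_2$, where $E_2$ obeys the same bounds as $E_1$. By (4.6), the chain
$$V=\sum_jV_j-E_1-E_2$$
satisfies $\delta V=0$ in $\mathbb R^3\setminus\{0\}$.

**Step 4: positivity.** Assign each triangle of $E_1$ or $E_2$ produced at level $j$ to a triangle of $h_j\mathcal T_R$ containing it. The latter lies within distance $Ch_j$ of $A_j$, where $\chi_j\ge c$ for small $h$. Since *every* $a_P$ is strictly positive, its weight in $V_j$ is at least $ch2^{j\beta}$. It receives a bounded number of corrections, each of size at most $Ch^22^{j\beta}$.

Fix $h$ so small that, after discarding triangles of weight zero,
$$\text{each weight in }V_j\ >\ \text{the sum of the absolute corrections assigned to it.}\tag{4.7}$$
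Then $V$ is a varifold, with positive multiplicity on the remaining triangles of the $V_j$.

All choices commute with $x\mapsto x/2$. Thus, whenever $V$ contains the term $c[f]$, it also contains $2^\beta c[f/2]$. Modulo this dilation there are finitely many triangles. This gives the mass bounds in (i), and after multiplication by a constant also $\theta\ge1$ in $B_1$.

Cutting off a test field in $B_\rho$ changes its first variation by at most $C\rho^{-1}\|V\|(B_\rho)$, which tends to zero with $\rho$. So $V$ is stationary in all of $\mathbb R^3$. This proves (i).

**Step 5: integer multiplicities.** Let $\gamma\in\mathcal O'$. If $\beta=1/L$, put $m=2$. If $\beta=0$, put $L=m=1$.

Keep the triangles constructed above and regard their weights as unknowns, subject to $c_{2^{-L}f}=m\,c_f$. There are finitely many unknowns. Cut all edges at every vertex lying on them. The equation $\delta V=0$ then says that the total load on each resulting segment vanishes. All vertices are rational, and so is $\xi$ at all normals that occur. By (2.4), this is a finite homogeneous linear system with rational coefficients.

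Our solution satisfies the finitely many strict inequalities (4.7). Rational points are dense in the solution space, so some rational solution satisfies them too. In each orbit under dilation by $2^{-L}$, take the outermost triangle meeting $B_1$, and multiply by a common denominator of these weights. All other weights in $B_1$ arise from them by multiplication by powers of $m$, so they are integers. The mass bounds and stationarity at the origin follow as in Step 4. This proves (ii).

**Step 6: the case $\beta=0$.** Now $V$ is invariant under dilation by $2$. Hence $\Theta(r)=r^{-2}\|V\|(B_r)$ satisfies $\Theta(2r)=\Theta(r)$, and the tangent varifolds at the origin are exactly the dilates of $V$. It suffices to show that $\Theta$ is not constant.

Subdivide $V$ into convex polygons with positive weights. Consider one of them, whose plane has distance $\rho$ from the origin. The area of its part in $B_r$ is a $C^1$ function of $r$ for $r\ne\rho$. At $r=\rho$, the derivative jumps by $\rho$ times the angle that the polygon occupies at the foot of the perpendicular from the origin. Every such jump is nonnegative.

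The chain $V_0$ contains a horizontal square of positive weight with a corner at $(0,0,1)$. So the total jump at $r=1$ is positive, and $\Theta$ is not differentiable there. This proves (iii). ∎

## 5 Extension to other settings

### 5.1 Hypersurfaces in higher dimensions

**Corollary 5.1.** *For every $D\ge3$ there are smooth even elliptic integrands on $\mathbb R^D$, arbitrarily $C^\infty$-close to area, that admit a stationary integral hypersurface varifold in $B_1\times\mathbb R^{D-3}$ with infinite density along $\{0\}\times\mathbb R^{D-3}$.*

*Proof.* Take $\gamma$ and $V$ from Corollary 2.4. For $y=(y',y'')\in\mathbb R^3\times\mathbb R^{D-3}$, put
$$\tilde\gamma(y)=|y|+\eta\big(|y''|/|y|\big)\big(\gamma(y')-|y'|\big),$$
where the cutoff $\eta$ equals $1$ near $0$ and vanishes on $[\frac12,1]$. This integrand is close to area, and hence elliptic, when $\gamma$ is close to area. Its stress at $(n,0)$ is $\operatorname{diag}(S(n),\gamma(n)I)$. Therefore $V\times\mathbb R^{D-3}$ is stationary. Its mass in a small ball of radius $r$ centred on the axis is comparable to $r^{D-1-\beta}$. ∎

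### 5.2 Non-symmetric energies and curves

If $\gamma$ is not even, then $S(n)+S(-n)$ is twice the stress of its even part. When the even part belongs to $\mathcal O'$, taking each triangle of $V$ with both orientations gives an oriented integral varifold in $B_1$ that is stationary for $\gamma$ and has infinite density.

There is no such example for curves with an even elliptic energy $\int\phi(\tau)\,ds$. In this case the first variation is $\int\nabla\phi(\tau)\cdot D\Phi\,\tau\,d\|V\|$. Test it with $\Phi=\eta(\phi(x)/r)x$, and use $|\nabla\phi(\tau)\cdot x|\le\phi(x)$ and $|\nabla\phi(x)\cdot\tau|\le\phi(\tau)$. As in Proposition 2.1, the quantity $r^{-1}\int_{\{\phi(x)<r\}}\phi(\tau)\,d\|V\|$ is nondecreasing. So surfaces in $\mathbb R^3$ are the first case in which the density bound can fail.

## 6 Conclusions

Stationarity for an elliptic anisotropic energy does not imply bounded area ratios, existence of the density, or conical blow-ups. This is so even for integral varifolds of codimension one and for integrands arbitrarily close to area. The antisymmetric part of the surface energy matrix is the only source of a loss in the exponent, and for generic integrands a loss does occur.

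Our examples have junctions and large multiplicities, so they do not decide whether (1.2) holds for smooth surfaces. Integer multiplicities are obtained for a dense set of integrands, and real multiplicities at least one for an open dense set. We have not determined the optimal exponent for a given $\gamma$.
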